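\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\debar}{\bar{\partial}}
\newcommand{\ta}{\tilde{\alpha}}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}

\title{Unrestricted limits of residue integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f=(f_1,\ldots,f_k)$ define a complete intersection $Z$. We prove that the residue integral of $f$ converges unrestrictedly to the Coleff--Herrera current as soon as the log canonical threshold of $Z$ exceeds $k-1/2$, and that the minimal exponent of $Z$ plays the same role for poles of higher order. The bound is optimal: every hypersurface singularity lying strictly on the other side of it can be defined by two equations whose residue integral is unbounded.
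\end{abstract}

\maketitle

\section{Introduction}

Suppose that the holomorphic functions $f_1,\ldots,f_k$ on an $n$-dimensional complex manifold $X$ define a complete intersection $Z$, regarded as a possibly non-reduced complex space. Write $k=p+q$, fix integers $m_1,\ldots,m_k\geq 0$, and put $f^{m+1}=f_1^{m_1+1}\cdots f_k^{m_k+1}$ and $|m|=\sum m_j$. These data and a form $\varphi\in\D_{n,n-p}(X)$ determine the residue integral
\begin{equation*}
I(\epsilon)=\int_{T(\epsilon)}\frac{\varphi}{f^{m+1}},
\end{equation*}
where the tube $T(\epsilon)$ is given by $|f_j|^2=\epsilon_j$ for $j\leq p$ and $|f_j|^2>\epsilon_j$ for $j>p$. We consider it for \emph{regular} $\epsilon$. This means that, for each $J\supseteq\{1,\ldots,p\}$, the point $(\epsilon_j)_{j\in J}$ is a regular value of $(|f_j|^2)_{j\in J}$ on $\supp\varphi$. The regular $\epsilon$ form an open set of full measure in $(0,\infty)^k$, and $I$ is continuous there.

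Coleff and Herrera \cite{CH} and Passare \cite{Pa} showed that $I(\epsilon)$ converges when the $\epsilon_j$ tend to zero along an admissible path, on which each is eventually smaller than all powers of the next. The limit is the action on $\varphi$ of the current
\begin{equation*}
R_{f,m}=\debar\Big[\frac{1}{f_1^{m_1+1}}\Big]\wedge\cdots\wedge\debar\Big[\frac{1}{f_p^{m_p+1}}\Big]
\Big[\frac{1}{f_{p+1}^{m_{p+1}+1}}\Big]\cdots\Big[\frac{1}{f_k^{m_k+1}}\Big].
\end{equation*}
Coleff and Herrera asked whether the restriction on the path can be dropped. For $k=1$ there is no restriction \cite{HL}. For $k=2$, Passare and Tsikh \cite{PT} found that $f=(z^4,z^2+w^2+z^3)$ is a counterexample, and Bj\"ork \cite{Bj} constructed families in which $I$ is even unbounded.

Attention then turned to averages of $I$. Samuelsson \cite{Sam} proved that its iterated Mellin transform is always analytic near the origin. Bj\"ork and Samuelsson \cite{BS} proved that its averages against smooth cut-off functions always converge unrestrictedly. These theorems do not say when the integral itself converges. We show that this is governed by an invariant of the singularities of $Z$.

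Let $G\not\equiv0$ be a holomorphic germ vanishing at $a$, with local Bernstein--Sato polynomial $b(s)$. Its \emph{minimal exponent} $\ta_a(G)$ is minus the largest root of $b(s)/(s+1)$; it is $\infty$ if $dG(a)\neq0$. For $x_0\in Z$ we put
\begin{equation}\label{kappa}
\kappa=\inf_{y\in\C^k\setminus\{0\}}\ta_{(x_0,y)}\Big(\sum_j y_jf_j(x)\Big)-k .
\end{equation}
For $k=1$ this is $\ta_{x_0}(f)-1$. Chen, Dirks, Musta\c{t}\u{a} and Olano \cite{CDMO,CDM} have shown that $\kappa+k$ is the minimal exponent of $Z$, and that $\kappa$ depends only on the germ of $Z$. Moreover, $\kappa\geq j$ and $\kappa>j$ characterize $j$-Du Bois and $j$-rational singularities. Those papers are written for algebraic varieties, and we use them only to interpret our results.

\begin{theorem}\label{conv}
Assume that $|m|<2\kappa+1$, and let $0<\sigma<\min(1,2\kappa+1-|m|)$. Then $x_0$ has a neighborhood $U$ such that, for every $\varphi\in\D_{n,n-p}(U)$, the residue integral extends to a H\"older continuous function of exponent $\sigma/2$ on $[0,\infty)^k$ with value $R_{f,m}.\varphi$ at the origin. In particular, for all regular $\epsilon$,
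\begin{equation*}
|I(\epsilon)-R_{f,m}.\varphi|\leq C|\epsilon|^{\sigma/2}.
\end{equation*}
\end{theorem}

The number $2\kappa+1$ is the true threshold for every hypersurface singularity, isolated or not.

\begin{theorem}\label{div}
Let $g\not\equiv0$ be holomorphic near $0\in\C^n$ with $g(0)=0$ and $\alpha=\ta_0(g)<\infty$. For $d\geq2$, the mapping
\begin{equation*}
f(z,x)=\big(z,\;g(x)+z^d+z^{d+1}\big)
\end{equation*}
defines the space $\{g=0\}$ and has $\kappa=\alpha-1$. Let $p=2$, $q=0$ and $m=(0,\ell)$. There are a test form $\varphi$, with support in any prescribed neighborhood of the origin, and $c>0$ such that for all small $r>0$
\begin{equation}\label{lower}
\sup_{r^d/2\leq s\leq 2r^d}|I(r^2,s^2)|\geq c\,r^{1+2\alpha-d(\ell+1-2\alpha)} .
\end{equation}
Hence, if $\ell>2\kappa+1$ and $d$ is large, $I$ is unbounded near $\epsilon=0$.
\end{theorem}

For $m=0$ the answer can be stated without Bernstein--Sato theory. The log canonical threshold of $f$ at $x_0$ is the supremum of all $c$ such that $|f|^{-2c}$ is integrable near $x_0$.

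\begin{corollary}\label{lct}
Let $m=0$. If the log canonical threshold of $f$ at $x_0$ is larger than $k-1/2$, then $I(\epsilon)\to R_{f,0}.\varphi$ unrestrictedly for all $\varphi$ with support close to $x_0$. For each $k\geq2$ this becomes false, already for $q=0$, if $k-1/2$ is replaced by a smaller number.
\end{corollary}

Thus the question of Coleff and Herrera has an affirmative answer for all complete intersections with rational or Du Bois singularities, whichever equations are used. Among plane curve singularities, the hypothesis of the corollary singles out the simple ones. The example of Passare and Tsikh has threshold $1=k-1$. We leave two points open. We do not decide the borderline case $|m|=2\kappa+1$, and for singularities that are not hypersurface singularities we do not claim that the condition of Theorem \ref{conv} is necessary.

The analytic input for Theorem \ref{conv} is the following regularity statement, in which $C^s_*$ denotes the H\"older--Zygmund class of real order $s$.

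\begin{theorem}\label{direct}
If $s<2\kappa$, then $x_0$ has a neighborhood $U$ such that $f_*\phi\in C_*^s(\C^k)$ for all $\phi\in\D_{n,n}(U)$. If $s>2\kappa$, there is no such neighborhood.
\end{theorem}

Direct images of smooth forms have been studied from several sides. For $k=1$ they have asymptotic expansions, by Barlet \cite{Ba}. The first singular term is given by the minimal exponent, by Loeser \cite{Lo} for isolated singularities and by Davis, L\H{o}rincz and Yang \cite{DLY} in general. For arbitrary $k$, Aizenbud and Avni \cite{AA} over $p$-adic fields, and Reiser \cite{Re} in the archimedean case, proved continuity when the fibers have rational singularities. Integrability exponents are studied in \cite{GHS}. For $s<0$, the first half of Theorem \ref{direct} can also be deduced from the semicontinuity theorem of Demailly and Koll\'ar \cite{DK}.

Some of the ideas below have clear precedents. That the residue integral is a torus mean of a fiber integral is classical. Passing from high moments to pointwise bounds is an old device from the theory of exponential sums. The restriction theorem and the Thom--Sebastiani formula are used together by Musta\c{t}\u{a} and Popa \cite{MP}. The polynomial $z^d+z^{d+1}$ is modeled on the example in \cite{PT}.

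Section \ref{steps} describes the argument for simple poles and $q=0$. Section \ref{example} works out by hand an instance of the divergence in Theorem \ref{div}. Complete proofs follow in Section \ref{proofs}, which is independent of these two sections.

\section{The main steps of the proof}\label{steps}

Let $q=0$ and $m=0$. The direct image of $\varphi$ is a $(k,0)$-current $u\,dw$ on $\C^k$. At a regular value $w$, the number $u(w)$ is the integral of $\varphi/df$ over $\{f=w\}$. By Fubini's theorem, $I(\epsilon)$ is a constant times the mean value of $u$ over the torus $\{|w_j|^2=\epsilon_j\}$. So it is enough to prove that $u$ is continuous.

Since $\debar$ commutes with $f_*$, each $\partial u/\partial\bar w_j$ is, up to a constant, the direct image of the form $\debar\varphi\wedge\bigwedge_{i\neq j}d\bar f_i$, which has top degree. Theorem \ref{direct} gives these derivatives any regularity below $2\kappa$. The $\debar$-system is elliptic, so $u$ has any regularity below $2\kappa+1$. This is where the threshold comes from.

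The part of $f_*\phi$ with frequencies of size $\tau$ is a constant times $\tau^{2k}A_\tau(w)$, where
\begin{equation}\label{Atau}
A_\tau(w)=\iint e^{i\tau\real\, y\cdot(f(x)-w)}\,\psi(y)\,\phi(x)\,dV(y).
\end{equation}
Here $y\cdot w=\sum y_jw_j$, the function $\psi$ is supported in an annulus, and $dV$ is Lebesgue measure. For $w=0$ the phase is the function in \eqref{kappa}, and its Bernstein--Sato equation gives the decay we need. That equation does not survive a change of $w$. However, $\int|A_\tau(w)|^{2L}dV(w)$ is a single oscillatory integral, and its phase restricts on $\{w=0\}$ to a sum of $2L$ independent copies of the old one. The minimal exponent of this phase is therefore at least $2L(\kappa+k)$. Passing from the moment to a pointwise bound costs a power of $\tau$ that does not depend on $L$, and this loss becomes negligible when we take the $2L$-th root.

For Theorem \ref{div} it is not enough that $u$ be unbounded, because its singular part may have mean zero on every torus. For the mapping in that theorem, $u$ is singular along the curve $w_2=w_1^d+w_1^{d+1}$. The tori with $|w_2|\approx|w_1|^d$ nearly contain a circle of this curve, and they detect the singularity at the scale $|w_1|^{d+1}$. The term $w_1^{d+1}$ destroys the circle symmetry that would otherwise cancel this contribution, at a price that is negligible for large $d$.

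\section{An example}\label{example}

Let $f=(z,x^N+P(z))$ in $\C^2$, with $N\geq2$ and $P(0)=0$, so that $\kappa=1/N-1$. Take $p=2$, $m=0$, and $\varphi=\bar x\,dz\wedge dx$ near the origin. Summing over the solutions of $x^N=v$ we find
\begin{equation*}
u(z,w)=|v|^{2/N}/v,\qquad v=w-P(z).
\end{equation*}
In the borderline case $N=2$ this function is bounded but discontinuous. From now on let $N\geq3$. With $z=re^{i\theta}$ we get
\begin{equation*}
I(r^2,s^2)=\pm2\pi\int_0^{2\pi}\frac{|P(z)|^{2/N}}{P(z)}\,h\Big(\frac{s}{|P(z)|}\Big)\,d\theta,
\qquad
h(t)=\frac1{2\pi}\int_0^{2\pi}\frac{|te^{i\gamma}-1|^{2/N}}{te^{i\gamma}-1}\,d\gamma .
\end{equation*}
If $P=z^d$, the integral vanishes identically although $u$ is unbounded.

Now let $P=z^d+z^{d+1}$. Put $t=1+\delta$ and $D=|te^{i\gamma}-1|^2=\delta^2+2t(1-\cos\gamma)$. Then
\begin{equation*}
2\pi h(1+\delta)=\Big(\delta+\frac{\delta^2}{2}\Big)\int_0^{2\pi}D^{1/N-1}d\gamma-\frac12\int_0^{2\pi}D^{1/N}d\gamma .
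\end{equation*}
The second integral is a $C^1$ function of $\delta$, and the first is asymptotic to a positive multiple of $|\delta|^{2/N-1}$. Hence
\begin{equation*}
h(1+\delta)=h(1)+(c+o(1))\sgn(\delta)|\delta|^{2/N},\qquad c>0 .
\end{equation*}
For $s=r^d$ we have $\delta=-r\cos\theta+O(r^2)$. Therefore
\begin{equation*}
|I(r^2,r^{2d})|=r^{2(d+1)/N-d}\Big(2\pi c\,\Big|\int_0^{2\pi}e^{-id\theta}\sgn(\cos\theta)|\cos\theta|^{2/N}d\theta\Big|+o(1)\Big).
\end{equation*}
For odd $d$ the last integral is a non-zero multiple of $1/\Gamma(1+1/N-d/2)$, so it does not vanish. For instance, $f=(z,x^3+z^3+z^4)$ gives $|I(r^2,r^6)|\sim Cr^{-1/3}$ with $C>0$.

\begin{remark}
The mappings $(z,x^3+z^3)$ and $(z,x^3+z^3+z^4)$ generate the same ideal and have the same residue current. Beyond the threshold, the behavior of the residue integral thus depends on the equations and not only on $Z$.
\end{remark}

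\section{The proofs}\label{proofs}

We rely on the following known results. In (A)--(D), $G$ and $H$ are non-zero holomorphic germs vanishing at the origin, and $W$ is a sufficiently small ball about the origin in the space $\C^M$ where $G$ is defined.

\begin{itemize}
\item[(A)] $\ta_0(G(x)+H(y))=\ta_0(G)+\ta_0(H)$. See \cite[Theorem 0.8]{Sai} and \cite[Theorem 2.2]{MSS}.

\item[(B)] If $Y$ is a submanifold through $0$ and $G|_Y\not\equiv0$, then $\ta_0(G|_Y)\leq\ta_0(G)$. See \cite[Theorem E]{MP}; on complex manifolds it follows from the restriction theorem in \cite{SY}.

\item[(C)] For $\phi\in\D_{M,M}(W)$, the density of $G_*\phi$ is integrable and smooth outside $0$. At $0$ it has a termwise differentiable asymptotic expansion in the functions $w^{a-1}\bar w^{a'-1}\log^l|w|$, where $a-a'\in\Z$. The exponents $a,a'$ lie in finitely many progressions $r+\N$, and $l$ is bounded, independently of $\phi$. The coefficients are currents in $\phi$. This is Barlet's theorem \cite{Ba}. It is stated there for fiber integrals of $(M-1,M-1)$-forms, and it applies because a power of $G$ lies in the Jacobian ideal.

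\item[(D)] If $\ta_0(G)<\infty$, then $-\ta_0(G)$ is a pole of $\Gamma(\lambda+1)^{-1}\int|G|^{2\lambda}\phi$ for some $\phi\in\D_{M,M}(W)$. See \cite[Theorem 1.1]{DLY}.

\item[(E)] The Mellin transform $\int I(s)\,d(s_1^{\lambda_1})\cdots d(s_k^{\lambda_k})$, defined for large $\real\lambda_j$, continues analytically to a neighborhood of $\{\real\lambda_j\geq0\text{ for all }j\}$. Its value at $0$ is $R_{f,m}.\varphi$. See \cite{Sam} and \cite{Y}, applied to the functions $f_j^{m_j+1}$.
\end{itemize}

We identify top degree currents on $\C^k$ with distributions and write $\hat u(\eta)=\langle u,e^{i\real\,\eta\cdot w}\rangle$. Fix $\psi_0\in\D(\C^k\setminus\{0\})$ with $\sum_{\nu\in\Z}\psi_0(2^{-\nu}\eta)=1$ for $\eta\neq0$. A compactly supported $u$ belongs to $C_*^s$ if and only if
\begin{equation}\label{LP}
\sup_w\Big|\int e^{-i\real\,\eta\cdot w}\,\psi(\eta/\tau)\,\hat u(\eta)\,dV(\eta)\Big|=O(\tau^{-s}),\qquad\tau\to\infty,
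\end{equation}
for $\psi=\psi_0$. In that case \eqref{LP} holds uniformly for $\psi$ in bounded subsets of $\D(\C^k\setminus\{0\})$.

For $0<s<1$, $C_*^s$ is the usual H\"older class, and differentiation lowers $s$ by one. Convolution with a locally finite measure maps compactly supported elements of $C_*^s$ into $C^s_{*,\mathrm{loc}}$. Finally, if all $\partial u/\partial\bar w_j$ are in $C^s_{*,\mathrm{loc}}$, then $\Delta u\in C^{s-1}_{*,\mathrm{loc}}$, and so $u\in C^{s+1}_{*,\mathrm{loc}}$.

The first lemma puts (C) and (D) in the form that we need.

\begin{lemma}\label{asymp}
Let $\alpha=\ta_0(G)$, and for $\phi\in\D_{M,M}(W)$ and $\xi\in\C$ put $E_\phi(\xi)=\int e^{i\real(\xi G)}\phi$. If $\alpha=\infty$, then $E_\phi$ is rapidly decreasing. Otherwise there are polynomials $Q_\phi$ and $\delta>0$ such that
\begin{equation}\label{Easymp}
E_\phi(\xi)=|\xi|^{-2\alpha}Q_\phi(\log|\xi|)+O(|\xi|^{-2\alpha-\delta}),\qquad\xi\to\infty,
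\end{equation}
and each differentiation improves the error term by a factor $|\xi|^{-1}$. The coefficients of $Q_\phi$ are currents in $\phi$ with support in $\{G=0\}$, and not all of these currents are zero.
\end{lemma}

\begin{proof}
If $\alpha=\infty$, then $G$ is a coordinate and there is nothing to prove. In general, $E_\phi$ is the Fourier transform of $G_*\phi$. By (C) it has a termwise differentiable expansion at infinity in the functions $\xi^{-a}\bar\xi^{-a'}\log^l|\xi|$. The coefficients are currents in $\phi$, supported in $\{G=0\}$. We claim that $a\geq\alpha$ in every term that occurs.

Start from the equation $b(s)G^s=\mathcal P(s)G^{s+1}$ on $W$, and write $b(s)=(s+1)\tilde b(s)$. Setting $s=-1$ gives $\mathcal P(-1)1=0$. Hence $\mathcal P(s)=(s+1)\sum_\nu s^\nu\mathcal P_\nu+\sum_j\mathcal A_j\partial_j$ with holomorphic differential operators $\mathcal P_\nu$ and $\mathcal A_j$. Cancelling $s+1$ we get
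\begin{equation*}
\tilde b(s)G^s=\sum_\nu s^\nu\mathcal P_\nu G^{s+1}+\sum_j\mathcal A_j\big((\partial_jG)G^s\big).
\end{equation*}
Multiply by $(i\xi/2)^s/s!$ and sum over $s\in\N$. With $e=e^{i\xi G/2}$ and $\vartheta=\xi\,\partial/\partial\xi$ this gives
\begin{equation*}
\tilde b(\vartheta)e=\sum_\nu\vartheta^\nu\mathcal P_\nu(Ge)+\sum_j\mathcal A_j\big((\partial_jG)e\big).
\end{equation*}
Here $Ge=-2i\xi^{-1}\vartheta e$ and $(\partial_jG)e=-2i\xi^{-1}\partial_je$. All the operators commute with multiplication by the antiholomorphic function $e^{i\overline{\xi G}/2}$. Multiplying by this function and integrating by parts against $\phi$, we obtain
\begin{equation*}
\tilde b(\vartheta)E_\phi=\xi^{-1}\sum_\nu\vartheta^\nu E_{\phi_\nu},
\end{equation*}
a finite sum with $\phi_\nu\in\D_{M,M}(W)$.

Let $a_0$ be the smallest exponent $a$ that occurs for any $\phi$. On the right all exponents satisfy $a\geq a_0+1$. On the left, consider a term with $a=a_0$ and, for its value of $a'$, the highest power of the logarithm. Its coefficient is multiplied by $\tilde b(-a_0)$. So $\tilde b(-a_0)=0$, and the claim follows. Since $\overline{E_\phi(\xi)}=E_{\bar\phi}(-\xi)$, we also have $a'\geq\alpha$. This proves \eqref{Easymp}.

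The Fourier transform of $|w|^{2\lambda}/\Gamma(\lambda+1)$ is $\pi4^{\lambda+1}|\xi|^{-2\lambda-2}/\Gamma(-\lambda)$, and both are entire distribution valued functions of $\lambda$. If $Q_\phi=0$, Parseval's formula therefore shows that $\Gamma(\lambda+1)^{-1}\int|G|^{2\lambda}\phi$ is analytic for $\real\lambda>-\alpha-\delta/2$. By (D) this cannot happen for all $\phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{direct}]
Let $s<2\kappa$ and put $\alpha=k+s/2$. For $u=f_*\phi$, the integral in \eqref{LP} equals $\tau^{2k}A_\tau(w)$, with $A_\tau$ as in \eqref{Atau} and $\psi=\psi_0$. We must show that
\begin{equation}\label{goal}
\sup_w|A_\tau(w)|=O(\tau^{-2\alpha}).
\end{equation}
This is trivial if $\alpha\leq0$. Otherwise choose $\beta$ with $\alpha<\beta<\kappa+k$, and an integer $L$ so large that
\begin{equation}\label{L}
\frac{2L\beta-k}{L+k}>2\alpha .
\end{equation}

Consider the holomorphic function
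\begin{equation*}
\Phi(w,x^1,\ldots,x^{2L},y^1,\ldots,y^{2L})=\sum_{l=1}^{2L}y^l\cdot\big(f(x^l)-w\big).
\end{equation*}
Let $K=\supp\psi_0\cup(-\supp\psi_0)$, and let $S$ be the compact set where $w=0$, all $x^l=x_0$, and all $y^l\in K$. The function $\Phi$ vanishes on $S$. Its restriction to $\{w=0\}$ is a sum of $2L$ copies of $y\cdot f(x)$ in independent variables. By (A), (B) and \eqref{kappa}, the minimal exponent of $\Phi$ exceeds $2L\beta$ at every point of $S$.

By Lemma \ref{asymp} and a finite partition of unity, $S$ has a neighborhood $\Omega$ such that
\begin{equation*}
\int e^{i\tau\real\Phi}\,\Psi=O(\tau^{-4L\beta})
\end{equation*}
for all test forms $\Psi$ of top degree in $\Omega$. Choose a ball $B$ about $0\in\C^k$ and a neighborhood $U$ of $x_0$ with $B\times U^{2L}\times K^{2L}\subset\Omega$ and $f(U)\subset\frac18B$.

Let $\phi\in\D_{n,n}(U)$, and let $0\leq\chi\in\D(B)$ equal $1$ on $\frac12B$. Write $|A_\tau|^{2L}=A_\tau^L\bar A_\tau^L$, and replace $y$ by $-y$ in the conjugated factors. This exhibits $\int\chi|A_\tau|^{2L}dV$ as an integral of the above type, with $\Psi$ independent of $\tau$. Hence
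\begin{equation}\label{moment}
\int_{\frac12B}|A_\tau|^{2L}\,dV\leq C\tau^{-4L\beta}.
\end{equation}

We also have $|A_\tau|\leq C_0$ and $|\nabla A_\tau|\leq C_0\tau$. Let $w_0\in\frac14B$ and $t=|A_\tau(w_0)|$. Then $|A_\tau|\geq t/2$ on the ball of radius $t/(2C_0\tau)$ about $w_0$, and this ball lies in $\frac12B$ when $\tau$ is large. So \eqref{moment} gives $t^{2L}(t/\tau)^{2k}\leq C\tau^{-4L\beta}$. By \eqref{L}, $t\leq C\tau^{-2\alpha}$, with $C$ independent of $w_0$.

For $w\notin\frac14B$, the $y$-integral in \eqref{Atau} is $\hat\psi_0(\tau(f(x)-w))$, which is uniformly $O(\tau^{-\infty})$ for $x\in U$. This proves \eqref{goal}.

For the converse we first observe the following. Suppose that
\begin{equation}\label{tensor}
\iint e^{i\real(\xi\,y\cdot f(x))}\,\psi(y)\,\phi(x)\,dV(y)=O(|\xi|^{-2c})
\end{equation}
for all $\psi\in\D(\C^k\setminus\{0\})$ and all $\phi$ with support close to $x_0$. Then $\kappa+k\geq c$. Indeed, otherwise $y\cdot f(x)$ has minimal exponent less than $c$ at some point $(x_0,y_0)$. The corresponding currents in Lemma \ref{asymp} then vanish on all tensor products. So they vanish identically, which contradicts the lemma.

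Now if $u=f_*\phi\in C_*^s$, the left side of \eqref{tensor} equals $|\xi|^{-2k}\int\psi(\eta/\xi)\hat u(\eta)\,dV(\eta)$. This is $O(|\xi|^{-2k-s})$ by \eqref{LP}. If this holds for all $\phi$, then $s\leq2\kappa$.
\end{proof}

Next we write the residue integral as a mean value, for all $p$, $q$ and $m$. Let $\mu_0$ be normalized arc length on the unit circle. For an integer $a\geq1$, let $\mu_a$ be the probability measure $(a/\pi)(1-|\zeta|^2)^{a-1}dV(\zeta)$ on the unit disc. Put $\mu_m=\mu_{m_1}\otimes\cdots\otimes\mu_{m_k}$.

\begin{proposition}\label{mean}
Suppose that $f_*\phi\in C_*^s$ for all $\phi\in\D_{n,n}(U)$, and that $\sigma=s+1-|m|$ lies in $(0,1)$. For each $\varphi\in\D_{n,n-p}(U)$ there is a function $F$ on $\C^k$, locally H\"older continuous of exponent $\sigma$, such that for all regular $\epsilon$
\begin{equation}\label{meanformula}
I(\epsilon)=\int F\big(\sqrt{\epsilon_1}\,\zeta_1,\ldots,\sqrt{\epsilon_k}\,\zeta_k\big)\,d\mu_m(\zeta).
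\end{equation}
\end{proposition}

\begin{proof}
The current $f_*\varphi$ has compact support and bidegree $(k,q)$. Write it as
\begin{equation*}
f_*\varphi=\sum_{|J|=p}u_J\,dw\wedge\bigwedge_{i\notin J}d\bar w_i .
\end{equation*}
Up to a constant, $u_J$ is the direct image of $\varphi\wedge\bigwedge_{j\in J}d\bar f_j$. So $u_J\in C_*^s$. The same argument shows that all coefficients of $\debar f_*\varphi=\pm f_*\debar\varphi$ are in $C_*^s$.

Let $\debar_j=\partial/\partial\bar w_j$, and let $\mathcal C_j$ be convolution with $1/(\pi w_j)$ in the variable $w_j$. On compactly supported distributions, $\debar_j\mathcal C_j$ and $\mathcal C_j\debar_j$ are the identity. Put $J_0=\{1,\ldots,p\}$ and
\begin{equation*}
F_0=\mathcal C_{p+1}\cdots\mathcal C_k\,u_{J_0}.
\end{equation*}
We claim that $\debar_jF_0\in C^s_{*,\mathrm{loc}}$ for every $j$. If $j>p$, then $\debar_j$ cancels $\mathcal C_j$, and what remains is a convolution of $u_{J_0}$ with a locally finite measure. If $j\leq p$, one of the coefficients of $\debar f_*\varphi$ is
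\begin{equation*}
v=\pm\debar_ju_{J_0}+\sum_{i>p}\pm\debar_iu_{(J_0\setminus\{j\})\cup\{i\}} .
\end{equation*}
Apply $\mathcal C_{p+1}\cdots\mathcal C_k$. The term with index $i$ loses its derivative against $\mathcal C_i$. Thus $\debar_jF_0$ is a sum of convolutions of locally finite measures with $v$ and with various $u_J$, and the claim follows. Consequently $F_0\in C_{*,\mathrm{loc}}^{s+1}$ and $\partial^mF_0\in C^\sigma_{*,\mathrm{loc}}$.

Let $\chi$ be smooth on $[0,\infty)$, zero near $0$ and constant near $\infty$. Average the dilates of $\mu_a$ by the factor $\sqrt t$ against $\chi'(t)\,dt$. The result has a smooth compactly supported density $M_a\chi$, namely $M_0\chi=\chi'(|w|^2)/\pi$ and
\begin{equation*}
M_a\chi(w)=\frac a\pi\int_{|w|^2}^\infty(t-|w|^2)^{a-1}t^{-a}\chi'(t)\,dt,\qquad a\geq1 .
\end{equation*}
Differentiating $a$ times gives
\begin{equation}\label{onevar}
\frac{\pi}{a!}\Big(-\frac{\partial}{\partial w}\Big)^aM_a\chi=\frac{\chi'(|w|^2)}{w^a}=\frac{\partial}{\partial\bar w}\,\frac{\chi(|w|^2)}{w^{a+1}} .
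\end{equation}
The function $\chi(|w|^2)/w^{a+1}$ tends to zero at infinity. By Liouville's theorem it is the convolution of $1/(\pi w)$ with the left side of \eqref{onevar}.

Now take $k$ such functions $\chi_1,\ldots,\chi_k$. By the coarea formula, with the usual orientation of the tubes,
\begin{equation*}
\int I(\epsilon)\prod_j\chi_j'(\epsilon_j)\,d\epsilon
=\int_X\frac{\bigwedge_{j\leq p}\debar\chi_j(|f_j|^2)\prod_{j>p}\chi_j(|f_j|^2)}{f^{m+1}}\wedge\varphi .
\end{equation*}
The right side is the action of $f_*\varphi$ on a smooth form, and only the coefficient $u_{J_0}$ contributes. Use \eqref{onevar} for $j\leq p$ and its convolution with $1/(\pi w)$ for $j>p$. The right side then becomes
\begin{equation*}
c\,\Big\langle\partial^mF_0,\;\prod_jM_{m_j}\chi_j(w_j)\Big\rangle,
\end{equation*}
where $c$ depends only on $n$, $p$, $q$ and $m$. Put $F=c\,\partial^mF_0$. We have shown that the two sides of \eqref{meanformula} have the same integral against every product of test functions $\chi_j'$ on $(0,\infty)$. Both sides are continuous at regular $\epsilon$, so they agree there.
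\end{proof}

\begin{proof}[Proof of Theorem \ref{conv}]
The number $s=\sigma+|m|-1$ is less than $2\kappa$, so Theorem \ref{direct} and Proposition \ref{mean} apply. The right side of \eqref{meanformula} is defined on all of $[0,\infty)^k$, and it is locally H\"older continuous of exponent $\sigma$ in the variables $\sqrt{\epsilon_j}$. It vanishes when some $\epsilon_j$ exceeds the maximum of $|f_j|^2$ on $\supp\varphi$. Hence it is H\"older continuous of exponent $\sigma/2$ in $\epsilon$, with value $F(0)$ at the origin.

Since $I$ is bounded and has bounded support, the integral in (E) converges and is analytic when all $\real\lambda_j>0$. On a bounded box, the measures $d(s_1^{\lambda_1})\cdots d(s_k^{\lambda_k})$ tend weakly to the unit mass at the origin as the $\lambda_j$ decrease to $0$. So (E) gives $F(0)=R_{f,m}.\varphi$.
\end{proof}

\begin{remark}
Replacing $f$ by $f-w$ translates $f_*\varphi$, and hence $F$. For small $U$ and $w$, the same proof therefore gives $F(w)=R_{f-w,m}.\varphi$. Under the hypothesis of Theorem \ref{conv}, these residue currents thus depend H\"older continuously on $w$, and \eqref{meanformula} expresses the residue integral as an average of them.
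\end{remark}

\begin{proof}[Proof of Theorem \ref{div}]
Put $P(z)=z^d+z^{d+1}$. The ideal of $f$ is $(z,g)$. Moreover, $y\cdot f=y_1'z+y_2g(x)$, where $y_1'=y_1+y_2P(z)/z$ can replace $y_1$ as a coordinate. At $(z,x)=0$ this function is non-singular if $y_1\neq0$. If $y_1=0$ and $y_2\neq0$, its minimal exponent is $1+\alpha$ by (A). Thus $\kappa=\alpha-1$.

\smallskip
\emph{The test form.} Apply Lemma \ref{asymp} to $g$ in a small ball $W$. There is $\omega\in\D_{n,n-1}(W)$ with $Q_{\debar\omega}\neq0$. For otherwise the currents in the lemma would be $\debar$-closed, hence holomorphic functions, and they would vanish because they are supported in $\{g=0\}$. Let $Q=Q_{\debar\omega}$ and $E=E_{\debar\omega}$, and let $\rho$ be the density of $g_*\debar\omega$, so that $E=\hat\rho$. Take $\varphi=\chi(z)\,dz\wedge\omega$, where the cut-off function $\chi$ equals $1$ near $0$.

\smallskip
\emph{Testing against an oscillating function.} Let $r$ be small, $z=re^{i\theta}$, and $\beta\in\D((0,\infty))$. The coarea formula on $\{|z|=r\}\times W$ and Stokes' theorem in the variable $x$ give
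\begin{equation}\label{S}
\Big|\int\beta'(s)\,I(r^2,s^2)\,ds\Big|=|S|,\qquad
S=\int_0^{2\pi}\!\!\int_{\C}\rho(v)\,\frac{\beta(|v+P(z)|)}{(v+P(z))^{\ell+1}}\,dV(v)\,d\theta .
\end{equation}
Put $\nu=d(\ell+1)$, and fix $\Lambda>0$ such that
\begin{equation*}
\mathcal J=\int_0^{2\pi}e^{-i\nu\theta+i\Lambda\cos\theta}\,d\theta\neq0 .
\end{equation*}
This is possible because $\mathcal J$ is a non-zero multiple of the Bessel function $J_\nu(\Lambda)$. Let $\lambda=\Lambda/r$ and $\tau=\lambda r^{-d}$. Choose $\beta_0\in\D((1/2,2))$ with $\beta_0(1)=1$, and take
\begin{equation*}
\beta(s)=e^{i\tau s}\beta_0(s/r^d).
\end{equation*}
Then $\|\beta'\|_{L^1}\leq C/r$. By \eqref{S}, the estimate \eqref{lower} follows once we show that
\begin{equation}\label{Slower}
|S|\geq c\,r^{-\nu}\tau^{-2\alpha}.
\end{equation}

\smallskip
\emph{The inner integral.} Substitute $v=z^dt$, so that $v+P(z)=z^d(1+z+t)$, and let $h(t)=\beta_0(|t|)\,t^{-\ell-1}$. By Parseval's formula, the inner integral in $S$ is $z^{-\nu}$ times
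\begin{equation*}
Y(z)=\Big(\frac{\lambda}{2\pi}\Big)^2\iint e^{i\lambda(|1+z+t|-\real(\zeta t))}\,E(\lambda\zeta/z^d)\,h(1+z+t)\,dV(t)\,dV(\zeta).
\end{equation*}
The $t$-gradient of $|1+z+t|$ has length one, and $E$ is bounded. Integration by parts in $t$ therefore shows that we may insert a cut-off function in $\zeta$, equal to $1$ for $1/2\leq|\zeta|\leq2$ and supported in $1/4<|\zeta|<4$. The error is $O(\lambda^{-\infty})=O(r^\infty)$.

On the support of this cut-off function, Lemma \ref{asymp} shows that $E(\lambda\zeta/z^d)$ and all its $\zeta$-derivatives are $O(\tau^{-2\alpha}|Q(\log\tau)|)$. The phase has exactly one critical point, at $t=0$ and $\zeta=\zeta_0=(1+\bar z)/|1+z|$. Its Hessian there has a vanishing $\zeta\zeta$-block and an orthogonal $t\zeta$-block, so it has determinant $1$ and signature $0$. The method of stationary phase \cite[Theorem 7.7.5]{Ho} gives, uniformly in $\theta$,
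\begin{equation*}
Y(z)=e^{i\lambda|1+z|}\,h(1+z)\,E(\lambda\zeta_0/z^d)+O\big(r\,\tau^{-2\alpha}|Q(\log\tau)|\big).
\end{equation*}

Now $|\lambda\zeta_0/z^d|=\tau$, $h(1+z)=1+O(r)$, and $\lambda|1+z|=\lambda+\Lambda\cos\theta+O(r)$. Using \eqref{Easymp} once more, we find
\begin{equation*}
Y(z)=e^{i\lambda}\,\tau^{-2\alpha}Q(\log\tau)\,\big(e^{i\Lambda\cos\theta}+o(1)\big),\qquad r\to0 .
\end{equation*}
Multiplying by $z^{-\nu}=r^{-\nu}e^{-i\nu\theta}$ and integrating in $\theta$ gives
\begin{equation*}
|S|=r^{-\nu}\tau^{-2\alpha}\,|Q(\log\tau)|\,\big(|\mathcal J|+o(1)\big).
\end{equation*}
Since $Q\neq0$ and $\mathcal J\neq0$, this proves \eqref{Slower}, and hence \eqref{lower}. If $\ell>2\kappa+1=2\alpha-1$, the exponent in \eqref{lower} is negative for large $d$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lct}]
Let $c>0$ be such that $|f|^{-2c}$ is integrable near $x_0$. The left side of \eqref{tensor} equals $\int\hat\psi(\xi f(x))\,\phi(x)$, and $|\hat\psi(\xi f)|\leq C|\xi|^{-2c}|f|^{-2c}$. So \eqref{tensor} holds, and $\kappa+k\geq c$. If the log canonical threshold exceeds $k-1/2$, then $2\kappa+1>0$, and Theorem \ref{conv} applies with $m=0$.

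For the second statement let $g=x_1^N+\cdots+x_n^N$ with $n/N<1/2$. Its minimal exponent and its log canonical threshold both equal $n/N$. Theorem \ref{div} with $\ell=0$ gives two equations whose residue integral is unbounded. Adjoining $k-2$ new coordinates as further equations multiplies this integral by $\pm(2\pi i)^{k-2}$. The resulting mapping has log canonical threshold $k-1+n/N$, which can be taken arbitrarily close to $k-1/2$.
\end{proof}

\end{document}
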